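\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\Ann}{\mathcal N}
\newcommand{\slope}{\mathfrak s}
\renewcommand{\Im}{\mathop{\rm Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\title[Yang--Mills connections on four-manifolds with holes]{Infinitely many solutions of the $SU(2)$ Yang--Mills Dirichlet problem on four-manifolds with holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Dirichlet problem for $SU(2)$ Yang--Mills connections on a compact oriented Riemannian four-manifold $X$. On the ball, Isobe and Marini found infinitely many solutions unless the boundary value extends both self-dually and anti-self-dually. Flat boundary values belong to this exceptional class, and Isobe showed that on a star-shaped domain they admit only flat solutions. We prove that if $\partial X$ is disconnected, or more generally if $H_3(X;\Z_2)\neq0$, there are infinitely many smooth solutions for {\sl every} metric and {\sl every} boundary value. In particular, every smooth bounded domain of $\R^4$ with a hole carries infinitely many irreducible non-minimizing Yang--Mills connections with zero boundary value. This solves the Yang--Mills version of Coron's problem, with no assumption on the size or the symmetry of the hole.
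\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In conformally invariant variational problems, the topology of the domain often decides whether solutions exist. The model case is the equation $-\Delta u=u^{(n+2)/(n-2)}$ with zero boundary values. By Pohozaev's identity it has no positive solution on a star-shaped domain. Coron \cite{Coron} found a solution on domains with a small hole, and Bahri and Coron \cite{BahriCoron} found one on every domain with nontrivial $\Z_2$-homology. Here we consider the effect of a hole on the Yang--Mills equation in dimension four.

Let $X$ be a compact, connected, oriented Riemannian four-manifold with nonempty smooth boundary, and let $X^\circ$ be its interior. We identify $SU(2)$ with the unit quaternions and its Lie algebra with $\Im\HH$. Fix a smooth $\Im\HH$-valued $1$-form $\gamma$ on $\partial X$. An {\sl extension} of $\gamma$ is a smooth connection $A$ on an $SU(2)$-bundle $P\to X$, together with a trivialization $\sigma$ of $P|_{\partial X}$ in which the tangential part $\iota^*A$ equals $\gamma$. Two extensions are equivalent if some bundle isomorphism preserves both the connection and $\sigma$. We set
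$$
E(A)=\int_X|F_A|^2,\qquad D(A)=\int_X|F_A^+|^2,\qquad \kappa(A)=E(A)-2D(A),
$$
where $F_A^+$ is the self-dual part of the curvature. By Chern--Weil theory, $\kappa(A)$ depends only on $(P,\sigma)$. It ranges over a coset of $4\pi^2\Z$ and determines the isomorphism class of $(P,\sigma)$. The Dirichlet problem asks for extensions that are critical points of $E$:
\begin{equation}\label{e:dirichlet}
\left\{
\begin{aligned}
d_A^*F_A&=0&&\text{in }X,\\
\iota^*A&=\gamma&&\text{on }\partial X.
\end{aligned}
\right.
\end{equation}

\vspace{0.3cm}

{\bf Multiplicity for the Dirichlet problem.}
Marini \cite{Marini} solved \eqref{e:dirichlet} by minimization and developed the boundary regularity theory. On the ball, Isobe and Marini \cite{IM} obtained minimizers in infinitely many topological classes, except when $\gamma$ has both a self-dual and an anti-self-dual extension. In that case their method gives only finitely many solutions. For suitable small non-flat boundary values on the ball, they later constructed non-minimizing solutions by a perturbation argument \cite{IM2}. Our first result shows that in the presence of a hole no boundary value is exceptional.

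\begin{theorem}\label{t:holes}
Suppose that $H_3(X;\Z_2)\neq0$, as is the case when $\partial X$ is disconnected. Then for every smooth $\gamma$ there are smooth solutions $A_n$ of \eqref{e:dirichlet} such that
\begin{equation}\label{e:conclusion}
D(A_n)>0\quad\text{for all }n,\qquad D(A_n)\to0.
\end{equation}
In particular, \eqref{e:dirichlet} has infinitely many gauge inequivalent solutions.
\end{theorem}

\vspace{0.3cm}

{\bf The zero boundary value.}
The counterpart of Coron's problem is the case $\gamma=0$. Here minimization gives only flat connections, and Isobe \cite{Isobe} proved that on a star-shaped domain every solution is flat. So Theorem \ref{t:holes} is false without a topological hypothesis. The paper \cite{Isobe} also contains special examples of non-minimal solutions. To our knowledge, no existence theorem was available for a general domain with a hole.

\begin{theorem}\label{t:zero}
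Let $\gamma=0$.

(1) Suppose that there is a nontrivial homomorphism $\pi_1(X/\partial X)\to SU(2)$, as is the case when $\partial X$ is disconnected. Then \eqref{e:dirichlet} has infinitely many inequivalent solutions which are irreducible and do not minimize $E$ in their topological class.

(2) Let $X=\overline\Omega$, where $\Omega\subset\R^4$ is a smooth bounded domain with $H_2(\Omega;\Z)\neq0$ or $H_3(\Omega;\Z)\neq0$. Then \eqref{e:dirichlet} has infinitely many inequivalent non-flat solutions. This applies to every simply connected $\Omega$ which is not contractible.
\end{theorem}

In part (2), the case $H_2\neq0$ is elementary, since there are then abelian solutions. We do not treat the solid torus $S^1\times B^3$, and we do not determine which topological classes contain the solutions $A_n$.

\vspace{0.3cm}

{\bf The main difficulty and the anti-self-dual extensions.}
Coron's argument uses a small hole to keep the min-max level close to the energy of one bubble. For a large hole this level is not controlled. The argument of \cite{BahriCoron} then relies on the classification of bubbles and on their mutual attraction. Neither is available here. Instantons of the same sign do not attract, and $S^4$ carries non-minimal Yang--Mills connections \cite{SSU,SadunSegert}, which are not classified. See \cite{Taubes88} for the resulting problems in Morse theory and \cite{WaldronYin} for recent work on bubbling.

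We control $D$ and let $E$ be large. Inserting many instantons makes $D$ uniformly small along any compact family of connections. This stabilization idea is due to Taubes \cite{Taubes89} on closed manifolds; see also \cite{Donaldson}. Once $D$ is small, all bubbles are anti-self-dual. If \eqref{e:conclusion} failed, the family could therefore be pushed towards the set
$$
\M(\gamma)=\{\text{anti-self-dual extensions of }\gamma\}/\text{equivalence}.
$$
On a closed manifold, the moduli space of instantons grows with the charge. With a Dirichlet condition, unique continuation shows that $\M(\gamma)$ is one fixed compact polyhedron, however many instantons have been inserted. We turn this rigidity into a topological contradiction. The outcome is our main theorem, from which Theorems \ref{t:holes} and \ref{t:zero} are deduced in Section \ref{s:holes}.

\begin{theorem}\label{t:main}
Suppose that $\M(\gamma)$ does not have the rational homology of a point. Then \eqref{e:dirichlet} has a sequence of smooth solutions satisfying \eqref{e:conclusion}.
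\end{theorem}

The hypothesis includes the case $\M(\gamma)=\emptyset$, which corresponds to the situation of \cite{IM}. The new case is $\M(\gamma)\neq\emptyset$.

\section{The approximation}

\subsection{The BPST instanton.}
For $y\in\HH$ write $r=|y|$, and put
$$
\theta=\frac{\Im(y\,d\bar y)}{r^2},\qquad \omega=dy\wedge d\bar y,\qquad f_\lambda=\frac{\lambda^2}{\lambda^2+r^2}.
$$
The three components of $\omega$ form an orthogonal basis of the self-dual $2$-forms, and they have equal length. For a radial function $f$ we have (see the Appendix)
\begin{equation}\label{e:radial}
F^+_{f\theta}=\frac{rf'+2f(1-f)}{4r^2}\,\omega.
\end{equation}
Thus $f_\lambda\theta$ is anti-self-dual. It is the instanton of \cite{BPST} with scale $\lambda$, written in the singular gauge.

\subsection{The anti-self-dual extensions.}\label{s:asd}
We begin with a unique continuation lemma. Its proof is the convexity argument of Agmon and Nirenberg \cite{AN}, as used in \cite[\S4.3.4]{DK}.

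\begin{lemma}\label{l:uc}
Let $Y$ be a closed oriented three-manifold, and give $[0,T]\times Y$ a metric $dt^2+g_t$. Two smooth anti-self-dual connections in temporal gauge which agree at $t=0$ agree for all $t$.
\end{lemma}

\begin{proof}
The difference $b$ satisfies $\partial_tb=L_tb+h$ with $|h|\le C|b|$, where $L_t=\pm *_td$ is symmetric in $L^2(g_t)$. Let $M=\|b\|^2_{L^2(g_t)}$ and $Q=\langle b,L_tb\rangle_{L^2(g_t)}$. Since $Q=\pm\int_Y\langle b\wedge db\rangle$ does not involve the metric,
$$
M'=2Q+O(M),\qquad Q'=2\langle L_tb+h,L_tb\rangle.
$$
Where $M>0$, set $q=Q/M$ and $w=L_tb-qb$. Then $w\perp b$, and
$$
q'=\frac{2\|w\|^2+2\langle h,w\rangle}{M}+O(|q|)\ge-C(1+|q|).
$$
Suppose that $M(t_0)=0$ and $M>0$ on $(t_0,t_1]$. Integrating backwards from $t_1$ shows that $q$ is bounded above on this interval. So is $(\log M)'$, and hence $\log M$ is bounded below. This contradicts $M(t_0)=0$.
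\end{proof}

Let $A$ and $A'$ be anti-self-dual extensions of $\gamma$. The lemma has two consequences.
\begin{enumerate}
\item[(a)] The identification of the two bundles over $\partial X$ extends, by normal parallel transport, to a connection-preserving isomorphism over a fixed collar.
\item[(b)] A connection-preserving isomorphism near $x\in X^\circ$ extends, by radial parallel transport, to any normal coordinate ball about $x$ in $X^\circ$. It can therefore be continued along paths, and it defines an isomorphism of the pull-backs to the universal cover $\widetilde X$.
\end{enumerate}

For the rest of this subsection assume that $\M(\gamma)\neq\emptyset$, and fix an anti-self-dual extension $A_0$ on a bundle $P_0$. Choose a base point $p_j$ on each boundary component. Let $G_j\subset SU(2)$ be the group of values at a lift of $p_j$ of the automorphisms of the pull-back of $A_0$ to $\widetilde X$. It is the centralizer of the restricted holonomy group, so it is closed and contains $-1$.

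For a path $\alpha$ with both ends on $\partial X$, let $h_\alpha(A)\in SU(2)$ be the parallel transport, written in the trivialization $\sigma$. Put
$$
c_A(\alpha)=h_\alpha(A)\,h_\alpha(A_0)^{-1}.
$$
Suppose that $A$ is anti-self-dual and that $\alpha$ runs from $p_i$ to $p_j$. Lift $\alpha$ to $\widetilde X$. By (a) and (b), each of its two ends determines an isomorphism between the pull-backs of $A_0$ and $A$, and $c_A(\alpha)$ is the ratio of these two isomorphisms. Hence $c=c_A$ depends only on the homotopy class of $\alpha$, and
\begin{equation}\label{e:cocycle}
\begin{gathered}
c(\alpha)\in G_j,\qquad c(\alpha)=1\ \text{ for loops in }\partial X,\\
c(\alpha'\alpha)=c(\alpha')\,h_{\alpha'}(A_0)\,c(\alpha)\,h_{\alpha'}(A_0)^{-1}.
\end{gathered}
\end{equation}
The function $c_A$ determines all parallel transports between base points, so it determines $A$ up to equivalence.

Conversely, let $c$ be a function on homotopy classes of paths between base points which satisfies \eqref{e:cocycle}. Cover $X$ by the collars of the boundary components and by finitely many simply connected open subsets of $X^\circ$, each joined to a base point by a path. A point $x$ in two of these sets determines a path $\alpha$ through $x$ between their base points. Transporting $c(\alpha)$ back to $x$ with $A_0$ gives a parallel automorphism of $P_0$ over the overlap. By \eqref{e:cocycle}, these automorphisms are well defined and form a cocycle. Regluing $P_0$ with them gives an anti-self-dual extension $A_c$ with $c_{A_c}=c$. It depends continuously on $c$, it equals $A_0$ on the collars, and $\kappa(A_c)=\kappa(A_0)$.

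Choose generators $\alpha_1,\dots,\alpha_N$ of the fundamental groupoid on the base points. Closed subgroups of $SU(2)$ are real algebraic, so we have proved the following.

\begin{lemma}\label{l:moduli}
The map $A\mapsto(c_A(\alpha_1),\dots,c_A(\alpha_N))$ identifies $\M(\gamma)$ with a compact real algebraic set $\M\subset\HH^N$. In particular, $\M$ is a finite polyhedron and a retract of a neighbourhood in $\HH^N$.
\end{lemma}

We need an extension of this map which is insensitive to bubbling. Thicken each $\alpha_l$ to an immersion $(v,s)\mapsto\alpha_{l,v}(s)$ of $\overline{B^3}\times[0,1]$ into $X$, with $\alpha_{l,0}=\alpha_l$ and with all endpoints on $\partial X$. Let $k_{l,v}$ be the parallel transport of $\gamma$ along $s\mapsto\alpha_{l,sv}(1)$. For an arbitrary extension $A$, define $H(A)\in\HH^N$ by
\begin{equation}\label{e:H}
H_l(A)=\frac1{|B^3|}\int_{B^3}k_{l,v}^{-1}\,c_A(\alpha_{l,v})\,k_{l,v}\,dv.
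\end{equation}
If $A$ is anti-self-dual, the integrand is independent of $v$ by homotopy invariance. Hence $H(A_c)=c$. Note also that a given point of $X$ lies on only finitely many of the arcs $\alpha_{l,v}$. If $\M(\gamma)=\emptyset$, all statements about $H$ below are to be ignored.

\subsection{The ansatz.}\label{s:ansatz}
Enlarge $X$ by an outer collar and extend the metric smoothly. Fix a smooth $1$-form $\Gamma$ on a two-sided collar of $\partial X$ with $\iota^*\Gamma=\gamma$. If $\M(\gamma)\neq\emptyset$, we take $\Gamma$ to agree on the inner side with $A_0$ in temporal gauge.

An extension is {\sl admissible} if near $\partial X$ it equals $\Gamma$ in a trivialization extending $\sigma$. A {\sl family} over a metrizable space $W$ is a bundle over $X\times W$, trivialized over $\partial X\times W$, with admissible connections $A_z$, $z\in W$. Locally in $W$, we require it to be a $C^\infty$-continuous family on a fixed smooth bundle, equal to $\Gamma$ on a fixed collar. By smoothing and partitions of unity, every such bundle over a finite complex carries a family, which may be prescribed over a subcomplex.

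We now describe the insertion of one instanton. For related constructions see \cite{Taubes84,IM,MR}. Let $A$ be smooth on a closed normal coordinate ball $B_\rho(x)\subset X^\circ$. An oriented orthonormal frame of $T_xX$ and a point of $P_x$ determine normal coordinates $y\in\HH$ and a radial gauge. Let $B$ be the connection form in this gauge.

Let $\beta$ be a smooth cut-off function with $\beta=0$ on $[0,1]$ and $\beta=1$ on $[2,\infty)$. For $\delta\in(0,\frac12)$, choose a smooth function $\zeta:[0,1]\to[0,1]$ which equals $1-s^4$ on $[0,1-\delta]$ and vanishes near $1$. We can do this with $|\zeta'|$ bounded independently of $\delta$. For $0<\lambda\le\rho/4$ set
\begin{equation}\label{e:ansatz}
A^\lambda=\beta(r/\lambda)\,B+\zeta(r/\rho)f_\lambda\,\theta\qquad\text{on }B_\rho(x)\setminus\{x\},
\end{equation}
and $A^\lambda=A$ outside the ball. We also put $A^0=A$.

\begin{lemma}\label{l:insert}
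For $\lambda>0$, the connection $A^\lambda$ extends smoothly over $x$ after the bundle is reglued by $y/|y|$, and $\kappa$ increases by $4\pi^2$. With $t=\lambda^2/\rho^4$, we have on $B_\rho(x)\setminus\{x\}$
\begin{equation}\label{e:insert}
\big|F^+_{A^\lambda}-F_A^++t\,\omega\big|\le C_0\,t\,\mathbf 1_{\{r\ge(1-\delta)\rho\}}+(C_0t+C_1)f_\lambda.
\end{equation}
Here $C_0$ depends only on the metric, and $C_1$ depends only on the metric and on $\sup_{B_\rho(x)}|F_A|$.
\end{lemma}

The proof is given in the Appendix. As $\lambda\to0$, the connections $A^\lambda$ converge to $A$ in $C^\infty_{loc}$ away from $x$, while $F^+_{A^\lambda}$ stays bounded by \eqref{e:insert}. By dominated convergence, $D(A^\lambda)$ and $H(A^\lambda)$ are therefore continuous up to $\lambda=0$, jointly with all other parameters.

\subsection{Reduction of the error.}
By \eqref{e:insert}, one insertion subtracts an almost constant form from $F^+$ on the whole ball. We use this to remove almost all of $F^+$ along a family.

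\begin{prop}\label{p:stab}
Let $(A_z)_{z\in W}$ be a family, let $\chi:W\to[0,1]$ be continuous with compact support, and let $\varepsilon>0$. There is an integer $J$ with the following property. For every compact $W'\subset W$ and every $\eta>0$, there is a family $(A'_z)_{z\in W'}$ with $\kappa(A'_z)=\kappa(A_z)+4\pi^2J$ such that
\begin{equation}\label{e:stab1}
\|F^+_{A'_z}\|_{L^2}\le(1-\chi(z))\|F^+_{A_z}\|_{L^2}+\varepsilon,
\end{equation}
and such that, whenever $\chi(z)=0$,
\begin{equation}\label{e:stab2}
D(A'_z)\le D(A_z)+\eta,\qquad |H(A'_z)-H(A_z)|\le\eta.
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1.} Choose a finite union $U$ of open balls with disjoint closures in $X^\circ$ such that $\|\chi(z)F^+_{A_z}\|_{L^2(X\setminus U)}\le\varepsilon/4$ for all $z$. The inclusion of each ball in $X$ is homotopic to a constant map into $\partial X$, so the bundle is trivial over $\overline U\times W$. Fix a trivialization there, and fix an oriented orthonormal coframe $e$ on $\overline U$, regarded as an $\HH$-valued $1$-form.

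Let $q_1,\dots,q_{12}\in SU(2)$ be lifts of the rotations of a regular tetrahedron, and put $\omega_j=q_j(e\wedge\bar e)q_j^{-1}$. The tetrahedral group acts absolutely irreducibly on $\R^3$. Its elements therefore span all $3\times3$ matrices and have sum zero. Hence the $\omega_j$ span $\Lambda^+\otimes\Im\HH$ and have sum zero. It follows that
$$
\chi(z)F^+_{A_z}(x)=\sum_{j=1}^{12}t_j(x,z)\,\omega_j(x)\qquad\text{on }\overline U\times W,
$$
with continuous functions $t_j\ge0$ that vanish where $\chi=0$.

{\bf Step 2.} We remove the twelve terms one at a time. We construct finite sets $\emptyset=S_0\subset S_1\subset\dots\subset S_{12}\subset U$ and connections $A^{(j)}_z$ on the original bundle over $X\setminus S_j$. These depend continuously on $z$ in $C^\infty_{loc}$, start from $A^{(0)}_z=A_z$, and satisfy
\begin{equation}\label{e:round}
\big\|F^+_{A^{(j)}_z}-F^+_{A^{(j-1)}_z}+\mathbf 1_U\,t_j\omega_j\big\|_{L^2}\le\varepsilon/24.
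\end{equation}

Suppose that $A^{(j-1)}$ has been constructed. Choose an open set $V\Subset U\setminus S_{j-1}$ such that $U\setminus V$ has small measure. On $\overline V\times\operatorname{supp}\chi$ the connection forms and curvatures of $A^{(j-1)}$ are bounded. By Vitali's theorem, there are finitely many disjoint closed balls $B_{\rho_i}(x_i)\subset V$ with $\rho_i\le\rho_*$ which cover $V$ up to a set of small measure. In the $i$-th ball, apply \eqref{e:ansatz} with
$$
\lambda_i(z)=\rho_i^2\sqrt{t_j(x_i,z)}.
$$
At $x_i$ we use the coframe $e$, and the fixed trivialization multiplied by $q_j$. We take $\rho_*$ so small that $\lambda_i\le\rho_i/8$. This defines $A^{(j)}$, and $S_j$ is obtained by adding the centres $x_i$ to $S_{j-1}$.

On the $i$-th ball, the form $t\omega$ in \eqref{e:insert} differs from $t_j\omega_j$ by $o(1)$ as $\rho_*\to0$, uniformly in $z$. Moreover $f_{\lambda_i}\le C\rho_i$ for $r\ge\rho_i^{3/2}$, so $\int_{B_{\rho_i}}f_{\lambda_i}^2\le C\rho_i^6$. The left side of \eqref{e:round} is therefore at most
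$$
C\sup t_j\,\Big(\delta^{1/2}+\big|U\setminus\textstyle\bigcup_iB_{\rho_i}(x_i)\big|^{1/2}\Big)+o(1),
$$
where $C$ is independent of $V$. We choose $\delta$ and $V$ first and then $\rho_*$, and obtain \eqref{e:round}. Summing over $j$ shows that $A^{(12)}$ satisfies \eqref{e:stab1} with $3\varepsilon/4$ in place of $\varepsilon$. Also, $A_z^{(12)}=A_z$ if $\chi(z)=0$.

{\bf Step 3.} Let $J=\#S_{12}$. Some of the scales $\lambda_i(z)$ may vanish, so $A^{(12)}$ is not yet a family. Repeat the construction with the same balls and frames, but with the scales $\lambda_i(z)+\tau$. For small $\tau>0$ this gives a family with exactly $J$ inserted instantons.

Each closed ball avoids all earlier centres. The result therefore depends continuously on $(z,\tau)\in W'\times[0,\tau_0]$ in $C^\infty_{loc}(X\setminus S_{12})$, and by Lemma \ref{l:insert} its self-dual curvature is uniformly bounded. Thus $D$ and $H$ are continuous on this compact set. Taking $\tau$ small gives \eqref{e:stab1} and \eqref{e:stab2}.
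\end{proof}

\section{Proof of the main theorem}

\subsection{The compactness statement.}
We measure variations in the conformally invariant norm
$$
\|a\|_A=\|d_Aa\|_{L^2}+\|a\|_{L^4},
$$
which also appears in \cite{BK}. The slope of the energy at $A$ is
$$
\slope(A)=\sup\Big\{\Big|\int_X\langle F_A,d_Aa\rangle\Big|:\ a\text{ smooth, }\operatorname{supp}a\subset X^\circ,\ \|a\|_A\le1\Big\}.
$$
For such $a$, the Bianchi identity gives $\int\langle F_A,d_Aa\rangle=2\int\langle F^+_A,d_Aa\rangle$. Hence
\begin{equation}\label{e:slope}
\slope(A)\le2D(A)^{1/2}.
\end{equation}
Since $F_{A+a}=F_A+d_Aa+a\wedge a$, we also have, for $D(A)\le1$ and $\|a\|_A\le1$,
\begin{equation}\label{e:taylor}
D(A+a)\le D(A)+\int_X\langle F_A,d_Aa\rangle+C_2\|a\|_A^2
\end{equation}
with a universal constant $C_2$.

\begin{prop}\label{p:compact}
There is a universal constant $\varepsilon_0\in(0,1)$ with the following property. Let $A_n$ be admissible extensions with
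$$
\sup_nE(A_n)<\infty,\qquad D(A_n)\le\varepsilon_0,\qquad\slope(A_n)\to0.
$$
Then there is a smooth solution $A_\infty$ of \eqref{e:dirichlet}, possibly on another bundle, such that along a subsequence
$$
D(A_n)\to D(A_\infty),\qquad H(A_n)\to H(A_\infty).
$$
\end{prop}

The proof of Proposition \ref{p:compact} occupies Section \ref{s:compact}.

\subsection{The topological obstruction.}
The hypothesis on $\M$ enters only through the next statement, which is proved in Section \ref{s:topology}.

\begin{prop}\label{p:top}
Suppose that $\M$ is nonempty and does not have the rational homology of a point. Then there exist
\begin{enumerate}
\item a finite complex $Z$, a subcomplex $Z_0$, and a continuous map $\pi:Z_0\to\M$ which has no continuous extension to $Z$;
\item a family over $W=Z\cup\big(Z_0\times(0,1]\big)$, where $Z_0\times\{1\}$ is identified with $Z_0$, such that
$$
D(A_{z,s})\to0,\qquad H(A_{z,s})\to\pi(z)\qquad\text{as }s\to0,
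$$
uniformly in $z\in Z_0$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{t:main}: the deformation argument.}
Assume, for a contradiction, that for some $\varepsilon\in(0,\varepsilon_0]$
\begin{equation}\label{e:gap}
\text{no solution of \eqref{e:dirichlet}, on any bundle, satisfies }0<D(A)\le\varepsilon.
\end{equation}
In Steps 1--3 we suppose that $\M\neq\emptyset$. Fix a retraction $\mathcal R$ of a neighbourhood $\mathcal O=\{\operatorname{dist}(\cdot,\M)<r_0\}$ onto $\M$.

{\bf Step 1.} Take the family of Proposition \ref{p:top}. Choose $\chi$ with compact support such that $\chi=1$ wherever $D(A_z)\ge\varepsilon/4$. Apply Proposition \ref{p:stab} with $\sqrt\varepsilon/2$ in place of $\varepsilon$. This fixes $J$. Whatever $W'$ and $\eta$ we choose later, the resulting family satisfies
$$
D(A'_z)\le\varepsilon,\qquad E(A'_z)\le K:=\sup_W\kappa(A_z)+4\pi^2J+2\varepsilon.
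$$
Here $K$ is finite because $\kappa$ is locally constant on $W$.

By \eqref{e:slope} and Proposition \ref{p:compact}, there is $\delta_0\in(0,\varepsilon)$ such that, for admissible $A$,
\begin{equation}\label{e:near}
E(A)\le K\ \text{ and }\ D(A)\le\delta_0\quad\Longrightarrow\quad H(A)\in\mathcal O.
\end{equation}
Now take $W'=Z\cup(Z_0\times[s,1])$. By \eqref{e:stab2}, we can choose $s$ and $\eta$ so small that
\begin{equation}\label{e:end}
D(A'_{z,s})\le\delta_0/2,\qquad|H(A'_{z,s})-\pi(z)|<r_0\qquad\text{for all }z\in Z_0.
\end{equation}

{\bf Step 2.} By \eqref{e:gap} and Proposition \ref{p:compact}, there is $c_0>0$ such that $\slope(A)>c_0$ for every admissible $A$ with $E(A)\le K$ and $\delta_0/2\le D(A)\le\varepsilon$. So for each $z$ in the compact set $\{D(A'_z)\ge\delta_0/2\}$ there is a form $a_z$, supported in $X^\circ$, with
$$
\|a_z\|_{A'_z}<1,\qquad\int_X\langle F_{A'_z},d_{A'_z}a_z\rangle<-c_0.
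$$
These conditions are open in $z$ and convex in $a_z$. A partition of unity therefore gives a continuous choice of $a_z$.

Let $\psi:\R\to[0,1]$ be continuous, with $\psi=0$ on $(-\infty,\delta_0/2]$ and $\psi=1$ on $[\delta_0,\infty)$. Put $\psi_z=\psi(D(A'_z))$ and $h=\min\{1,c_0/(2C_2)\}$, and replace $A'_z$ by $A'_z+h\psi_za_z$. By \eqref{e:taylor}, this lowers $D$ by at least $hc_0\psi_z/2$. Since $\kappa$ is unchanged, $E$ does not increase. We can thus repeat the step with the same constants. After finitely many steps we reach a family $(A''_z)_{z\in W'}$ with $D(A''_z)\le\delta_0$ for all $z$. By \eqref{e:end}, it agrees with $A'$ on $Z_0\times\{s\}$.

{\bf Step 3.} By \eqref{e:near}, the map $z\mapsto\mathcal R(H(A''_z))$ is defined and continuous on $W'$. By \eqref{e:end}, its restriction to $Z_0\times\{s\}$ is homotopic to $\pi$. The same then holds for its restriction to $Z_0\times\{1\}$. By the homotopy extension property, $\pi$ extends to $Z$. This contradicts Proposition \ref{p:top}.

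{\bf Step 4.} Suppose finally that $\M=\emptyset$. Apply Proposition \ref{p:stab}, with $\chi=1$, to a single admissible extension. We obtain $A'$ with $D(A')\le\varepsilon$, and we set $K=E(A')$. By \eqref{e:slope} and Proposition \ref{p:compact}, there is $\delta_0\in(0,\varepsilon)$ such that no admissible extension has $E\le K$ and $D\le\delta_0$. Step 2 produces such an extension, which is again a contradiction. \qed

\section{Proof of Proposition \ref{p:compact}}\label{s:compact}

We extend every admissible connection by $\Gamma$ to the outer collar. Balls and annuli $\Ann(r,R)=\{r\le|y|\le R\}$ are taken in coordinate charts in which $\partial X$ is a hyperplane. They are always so small that, after the outer radius is rescaled to one, the metric is $C^2$-close to the Euclidean metric and $\Gamma$ is $C^1$-small. We call a ball or an annulus {\sl good} if it lies in $X^\circ$ or is centred on $\partial X$. In the first case we replace $\Gamma$ by $0$.

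We use the following results of Uhlenbeck \cite{U1,U2} in the interior and of Marini \cite{Marini} at the boundary.
\begin{enumerate}
\item[(U1)] A smooth connection on the unit ball with $\|F\|_{L^2}$ sufficiently small has a gauge in which $d^*A=0$ and $\|A\|_{H^1}\le C\|F\|_{L^2}$.
\item[(U2)] An $H^1$ weak solution of the Yang--Mills equation with $d^*A=0$ is smooth. On a half-ball it is smooth up to the flat face, provided that $\iota^*A$ is smooth there.
\item[(U3)] A smooth Yang--Mills connection of finite energy on a punctured ball extends smoothly over the puncture in a suitable gauge. The same holds on a half-ball punctured at a point of the flat face, provided that the boundary value is gauge equivalent to a connection which is smooth on the whole face.
\end{enumerate}

We also note that
\begin{equation}\label{e:test}
\Big|\int_X\langle F_A,d_Aa\rangle\Big|\le\slope(A)\|a\|_A\qquad\text{for all }a\in H^1\text{ with }\iota^*a=0.
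\end{equation}
Indeed, the extension of $a$ by zero lies in $L^4$ and has its exterior derivative in $L^2$. Pushing it inwards and mollifying approximates it in $\|\cdot\|_A$ by smooth forms supported in $X^\circ$.

\begin{lemma}\label{l:gauge}
There are constants $\eta_0,C>0$ such that the following holds for admissible $A$.

(1) Let $R\ge2r$. If $\Ann(r/4,R)$ is good and $\varepsilon:=\|F_A\|_{L^2(\Ann(r/4,R))}\le\eta_0$, then over $X\cap\Ann(r,R)$ there is a gauge, equal to $\sigma$ on $\partial X$, in which
$$
\|A\|_{L^4}\le C\big(\varepsilon+\|\Gamma\|_{L^4(\Ann(r,R))}\big).
$$

(2) If a good ball is rescaled to $B_1$ and $\|F_A\|_{L^2(B_1)}\le\eta_0$, then over $X\cap B_{1/2}$ there is a gauge, equal to $\sigma$ on $\partial X$, in which
$$
d^*A=0,\qquad\|A\|_{H^1}\le C\big(\|F_A\|_{L^2(B_1)}+\|\Gamma\|_{C^1(B_1)}\big).
$$
\end{lemma}

\begin{proof}
(1) All norms are scale invariant, so let $r=1$. We first ignore the boundary condition. Cover $\Ann(1/2,1)$ by two smoothly embedded balls in $\Ann(1/4,2)$ which overlap near a hyperplane through the origin, and apply (U1) in each. The transition function $g$ satisfies $\|dg\|_{L^4}\le C\varepsilon$. By Fubini's theorem, the same bound holds on some slice of $\Ann(1/2,1)$ parallel to the hyperplane. This slice is connected and three-dimensional. By Morrey's inequality, $g=g_0\exp\xi$ on it, with $g_0$ constant and $\|\xi\|_{W^{1,4}}\le C\varepsilon$. Extend $\xi$ off the slice with a cut-off, and use it to match the two gauges. After smoothing, we have a gauge on $\Ann(1/2,1)$ with $\|A\|_{L^4}\le C\varepsilon$.

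In this gauge, cut $A$ off to zero near $|y|=1/2$. This gives a connection on $B_R$ which equals $A$ on $\Ann(1,R)$ and whose curvature has $L^2$ norm at most $C\varepsilon$. Now (U1) on $B_R$ gives a gauge on $\Ann(1,R)$ with $\|A\|_{L^4}\le C\varepsilon$, where $C$ does not depend on $R$.

If the annulus is centred on $\partial X$, then on its outer half there is a gauge transformation $g$ to the given trivialization, in which the connection is $\Gamma$. It satisfies $\|dg\|_{L^4}\le\|A\|_{L^4}+\|\Gamma\|_{L^4}$. Applying the even reflection of $g$ on the inner half gives the required gauge.

(2) Only the boundary case is new. By (U1) and the same reflection, there is a gauge on the half-ball, equal to $\sigma$ on the flat face, in which $\|A\|_{L^4}$ is small. Choose a smooth convex domain $\Omega'$ with $X\cap B_{3/4}\subset\overline{\Omega'}\subset X\cap B_1$. Choose also $\varphi\in C_c^\infty(B_{3/4})$ equal to one on $B_{1/2}$.

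Apply the continuity argument of \cite{U1} to the path $t\varphi A$, $0\le t\le1$, using gauge transformations equal to $1$ on $\partial\Omega'$; compare \cite{Marini,BK}. Let $B$ be a Coulomb representative obtained in this way. Then $B-t\varphi\Gamma$ has zero tangential part on $\partial\Omega'$. Since $H^1(\Omega',\partial\Omega')=0$, Gaffney's inequality gives, for $p=2,3$,
$$
\|B\|_{W^{1,p}}\le C\big(\|F_B\|_{L^p}+\|B\|_{L^4}\|B\|_{W^{1,p}}+\|\Gamma\|_{C^1}\big).
$$
This is the a priori estimate needed for closedness. For openness, $d^*d_B$ is invertible on functions vanishing on $\partial\Omega'$ when $\|B\|_{L^4}$ is small. At $t=1$ we obtain the claim.
\end{proof}

Let $A_n$ be as in Proposition \ref{p:compact}, and consider the measures
$$
\mu_n=|F_{A_n}|^2\,d\mathrm{vol},\qquad\nu_n=|F^+_{A_n}|^2\,d\mathrm{vol}
$$
on $X$. We pass to subsequences without comment. Fix a small constant $e_0\in(0,\eta_0^2/2)$, to be determined in the next two proofs.

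\begin{lemma}\label{l:limit}
Consider either the original sequence, or its rescalings about points $x_n$ at scales $t_n\to0$. Suppose that the domains converge to $X_\infty$, which is $X$, $\R^4$ or a closed half-space. Suppose also that the measures $\mu_n$ converge to $\mu$, and let $S$ be the finite set $\{p:\mu(\{p\})\ge e_0\}$.

Then $A_n$ converges in $H^1_{loc}(X_\infty\setminus S)$, in local gauges equal to $\sigma$ on the boundary, to a Yang--Mills connection $A_\infty$ which extends smoothly over $S$. For the original sequence, $A_\infty$ solves \eqref{e:dirichlet}. For the rescaled sequences, $F^+_{A_\infty}=0$.
\end{lemma}

\begin{proof}
Near a point outside $S$, use the gauge of Lemma \ref{l:gauge}(2) on a small good ball. There $A_n\rightharpoonup A_\infty$ in $H^1$. The limit is a weak solution because $\slope(A_n)\to0$, and it is smooth by (U2). The metrics and the (rescaled) forms $\Gamma_n$ converge smoothly. Put
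$$
b_n=(A_n-\Gamma_n)-(A_\infty-\Gamma_\infty).
$$
Then $b_n\rightharpoonup0$ in $H^1$, $\iota^*b_n=0$, and $d^*b_n\to0$ in $L^2$. Let $\varphi$ be a cut-off function supported in the ball. Up to terms tending to zero in $L^2$,
$$
F_{A_n}=F_{A_\infty}+db_n+b_n\wedge b_n,\qquad d_{A_n}(\varphi^2b_n)=\varphi^2(db_n+2b_n\wedge b_n).
$$
The second expression tends weakly to zero. So \eqref{e:test} with $a=\varphi^2b_n$ gives
$$
\int\varphi^2\langle db_n+b_n\wedge b_n,\ db_n+2b_n\wedge b_n\rangle\to0.
$$
By the inequalities of Gaffney and Sobolev,
$$
\|\varphi\,b_n\wedge b_n\|_{L^2}\le C\|b_n\|_{L^4}\big(\|\varphi\,db_n\|_{L^2}+o(1)\big).
$$
If $e_0$ and the ball are small, then $\|b_n\|_{L^4}$ is small. Hence $\varphi\,db_n\to0$ in $L^2$, and $\varphi b_n\to0$ in $H^1$.

The transition functions between two such gauges satisfy $dg_n=g_nA_n'-A_ng_n$. They therefore converge in $W^{1,4}_{loc}$ to smooth limits. As in \cite{Sedlacek}, we obtain a smooth Yang--Mills connection over $X_\infty\setminus S$, with boundary value $\gamma$ at the original scale and $0$ otherwise. It extends over $S$ by (U3). The boundary trivialization extends as well, since it is bounded and solves an equation $dg=g\gamma'-\gamma''g$ with smooth coefficients.

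Suppose that $X_\infty=\R^4$. By (U3), $A_\infty$ extends to the round $S^4$, and $\|F^+_{A_\infty}\|_{L^2}^2\le\varepsilon_0$. The Weitzenb\"ock formula gives
$$
\int_{S^4}|\nabla F^+_{A_\infty}|^2+4|F^+_{A_\infty}|^2\le C\int_{S^4}|F^+_{A_\infty}|^3.
$$
By the inequalities of Kato and Sobolev, $F^+_{A_\infty}=0$ if $\varepsilon_0$ is small; this is the theorem of Min-Oo \cite{MinOo}.

Suppose that $X_\infty$ is a half-space. By conformal invariance and (U3), $A_\infty$ becomes a smooth solution on the closed unit ball with flat boundary value. Such a solution is flat by \cite{Isobe}. Indeed, Pohozaev's identity says that the normal and tangential parts of the curvature have the same $L^2$ norm on the boundary, so the curvature vanishes there. Extend $A_\infty$ smoothly beyond the ball, and extend $F^\pm_{A_\infty}$ by zero. These extensions solve the overdetermined elliptic equations $d_{A_\infty}F^\pm=0$, so they vanish by unique continuation \cite{Aronszajn}.
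\end{proof}

In particular, the atoms of $\mu$ are exactly the points of $S$.

Given centres $x_n$, call a sequence of radii $R_n\to0$ {\sl quiet} if
$$
\mu_n\big(\Ann(R_n/\Lambda,\Lambda R_n)\big)\to0\qquad\text{for every }\Lambda>1.
$$
We use the following diagonal argument. Suppose that the rescalings of $\mu_n$ and $\nu_n$ at a scale $t_n\to0$ converge, and let $\Lambda_n\to\infty$ slowly enough. Then $t_n/\Lambda_n$ and $\Lambda_nt_n$ are quiet. Moreover, the masses of $B_{t_n/\Lambda_n}$ and of $\Ann(t_n/\Lambda_n,\Lambda_nt_n)$ converge to the limit masses of $\{0\}$ and of $\R^4\setminus\{0\}$. In the same way, the mass of a limit measure at a point, at any scale including the original one, is the limit of the masses of balls with quiet radii.

\begin{lemma}\label{l:neck}
Let $r_n$ and $R_n$ be quiet, with $r_n/R_n\to0$. If $\limsup\mu_n(\Ann(r_n,R_n))<e_0$, then $\nu_n(\Ann(r_n,R_n))\to0$.
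\end{lemma}

\begin{proof}
First suppose that the annuli are good. We only use that the end pieces $\Ann(r_n/4,2r_n)$ and $\Ann(R_n/2,R_n)$ have energy $o(1)$. Let $\varepsilon_n$ be the $L^2$ norm of the curvature on $\Ann(r_n/4,R_n)$. In the gauge of Lemma \ref{l:gauge}(1) we have $\|A_n\|_{L^4}\le C\varepsilon_n+o(1)$.

Choose a cut-off function $\varphi$ supported in $\Ann(r_n,R_n)$ and equal to one on $\Ann(2r_n,R_n/2)$, with $\|d\varphi\|_{L^4}\le C$. For $a=\varphi(A_n-\Gamma)$ we have $\iota^*a=0$ and
$$
d_{A_n}a=\varphi F_{A_n}+\varphi A_n\wedge A_n+d\varphi\wedge(A_n-\Gamma)-\varphi\,d_{A_n}\Gamma.
$$
The third term is bounded in $L^2$ and is supported in the end pieces. The fourth tends to zero in $L^2$, because $R_n\to0$. Hence \eqref{e:test} gives
$$
\varepsilon_n^2\le C\varepsilon_n^3+o(1).
$$
If $e_0$ is small, it follows that $\varepsilon_n\to0$.

In general, let $d_n$ be the distance from the centre to $\partial X$. There are three cases.
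\begin{itemize}
\item If $d_n/R_n$ is bounded below, multiply $R_n$ by a small constant. The annulus is then good or disjoint from $X$.
\item If $d_n/r_n$ is bounded above, move the centre to the nearest point of $\partial X$ and multiply $r_n$ by a large constant. The annulus is then good.
\item If $r_n\ll d_n\ll R_n$, rescale by $d_n$. The limit of $\mu_n$ has no atom outside the origin, by the hypothesis on the energy. Lemma \ref{l:limit} then gives $\nu_n(\Ann(d_n/\Lambda_n,\Lambda_nd_n))\to0$ for a slow sequence $\Lambda_n\to\infty$, with both radii quiet. The two remaining annuli fall under the previous cases.
\end{itemize}
In the first two cases, quietness shows that the discarded regions and the new end pieces have energy $o(1)$.
\end{proof}

\begin{lemma}\label{l:cluster}
If $R_n$ is quiet for the centres $x_n$, then $\nu_n(B_{R_n}(x_n))\to0$.
\end{lemma}

\begin{proof}
We may assume that $\mu_n(B_{R_n}(x_n))\to m$. We argue by induction on the least integer $l$ with $m\le le_0/2$. The case $m=0$ is trivial.

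For $m>0$, put $m'=\min\{m,e_0\}/2$. Let $B_{r_n}(z_n)$ be a ball of least radius whose intersection with $B_{R_n}(x_n)$ has $\mu_n$-mass $m-m'$. Since $R_n$ is quiet, $r_n+|z_n-x_n|=o(R_n)$. We may therefore replace $x_n$ by $z_n$.

Rescale about $z_n$ by $r_n$. By the minimality of $r_n$, every atom of the limit of $\mu_n$ has mass at most $m-m'$. If there is an atom, then $m>e_0$, so $m'=e_0/2$. The induction hypothesis thus applies to the quiet balls carrying the atoms. Together with Lemma \ref{l:limit}, it shows that the rescaled measures $\nu_n$ tend to zero locally.

Hence $\nu_n(B_{\Lambda_nr_n})\to0$ for some $\Lambda_n\to\infty$ such that $\Lambda_nr_n$ is quiet and $\Lambda_nr_n\ll R_n$. The annulus $\Ann(\Lambda_nr_n,R_n)$ has energy at most $m'+o(1)$, and $m'<e_0$. Lemma \ref{l:neck} completes the induction.
\end{proof}

{\bf Proof of Proposition \ref{p:compact}.}
Apply Lemma \ref{l:limit} at the original scale. It gives a solution $A_\infty$, and $\nu_n$ converges to $|F^+_{A_\infty}|^2\,d\mathrm{vol}$ away from $S$. By Lemma \ref{l:cluster}, the limit of $\nu_n$ has no mass on $S$. Thus $D(A_n)\to D(A_\infty)$.

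All but finitely many of the arcs $\alpha_{l,v}$ avoid $S$. A thin tube about such an arc is covered by finitely many balls in which the connection forms converge in $L^4$ and the transition functions converge in $W^{1,4}$. By Fubini's theorem, along a subsequence and for almost every $v$, the connection forms converge in $L^1$ on $\alpha_{l,v}$ and the transition functions converge uniformly on it. So the parallel transports converge for almost every $v$. Dominated convergence in \eqref{e:H} gives $H(A_n)\to H(A_\infty)$. \qed

\section{Proof of Proposition \ref{p:top}}\label{s:topology}

In this section, homology and cohomology have rational coefficients. Let $\mathcal B$ be the space of based maps from $X/\partial X$ to $BSU(2)$. A bundle over $X\times T$ which is trivialized over $\partial X\times T$ is classified by a map $\Phi:T\to\mathcal B$. Let $c_2$ be the relative second Chern class of the universal bundle. For $a\in H^j(X)$, define
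$$
\mathsf m(a)=\int_Xc_2\smile a\ \in H^j(\mathcal B).
$$

The map $c_2:BSU(2)\to K(\Q,4)$ is a rational equivalence. It induces a rational equivalence on each component of the space of based maps from a finite complex \cite[Ch.~II]{HMR}. By Thom's theorem \cite{Thom}, a component of the space of based maps $X/\partial X\to K(\Q,4)$ is equivalent to $\prod_{j=1}^3K(H^{4-j}(X,\partial X),j)$. With Poincar\'e duality this gives the following description; compare \cite[\S5.1]{DK}.
\begin{equation}\label{e:thom}
\begin{gathered}
\text{The cohomology of each component of $\mathcal B$ is the free graded}\\
\text{commutative algebra on }\mathsf m\big(H^1(X)\oplus H^2(X)\oplus H^3(X)\big).
\end{gathered}
\end{equation}

{\bf Step 1.} We construct a space $T$, a map $\pi:T\to\M$, a bundle classified by a map $\Phi$ into one component of $\mathcal B$, and a homogeneous class $\phi\in H^*(\M)$ such that
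\begin{equation}\label{e:notimage}
\pi^*\phi\notin\operatorname{im}\Phi^*.
\end{equation}

Since $\kappa(A_c)$ is constant, the family $(A_c)_{c\in\M}$ is classified by a map $\Phi_0$ into one component of $\mathcal B$. If $\Phi_0^*$ is not surjective, we take $T=\M$, $\pi=\mathrm{id}$ and $\Phi=\Phi_0$.

Suppose instead that $\Phi_0^*$ is surjective. By \eqref{e:thom}, $\M$ is connected and its cohomology is generated in degrees at most three. Since $\M$ is not acyclic, there is a nonzero class $\phi\in H^d(\M)$ with $1\le d\le3$. Let $T$ be the space whose points consist of
\begin{itemize}
\item an element $c\in\M$ and three distinct points $x_1,x_2,x_3\in X^\circ$;
\item at each $x_i$, an oriented orthonormal frame and a point of the fibre of the bundle carrying $A_c$.
\end{itemize}
Let $\pi$ be the projection to $c$. Reglue the bundle of $A_c$ at the three points as in Lemma \ref{l:insert}, and let $\Phi$ classify the resulting bundle over $X\times T$.

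The space $T$ is a principal bundle over the product of $\M$ and the configuration space of the points $x_i$. Its group $(SO(4)\times SU(2))^3$ is connected and has no rational cohomology in degrees one and two. By the Leray spectral sequence, pull-back from the base is injective in degrees at most three. In particular $\pi^*\phi\neq0$.

The same argument applies to a fibre $T_0$ of $\pi$. Moreover, the diagonals have codimension four in $X^3$, so every cycle of dimension at most three can be moved off them. Hence
\begin{equation}\label{e:inj}
H^j(X^3)\to H^j(T_0)\quad\text{is injective for }j\le3.
\end{equation}

Over $X\times T_0$, regluing at $x_i$ changes $c_2$ by the Thom class of the graph of $x_i$, up to a fixed sign. So for $a\in H^j(X)$ with $j\ge1$,
$$
\Phi^*\mathsf m(a)|_{T_0}=\pm(x_1^*a+x_2^*a+x_3^*a).
$$
Consider a nonzero polynomial $\xi$ of degree $d$ in the classes $\mathsf m(a)$. Let $\ell\le3$ be the largest number of factors in any of its monomials. Substitute $x_1^*a+x_2^*a+x_3^*a$ for $\mathsf m(a)$, and look at the K\"unneth component which has positive degree in exactly the first $\ell$ factors of $X^3$. It is the graded symmetrization of the part of $\xi$ with $\ell$ factors, so it is nonzero. By \eqref{e:inj}, $\Phi^*\xi|_{T_0}\neq0$.

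Now suppose that $\pi^*\phi=\Phi^*\xi$. The left side vanishes on $T_0$, so $\xi=0$. This contradicts $\pi^*\phi\neq0$, and \eqref{e:notimage} follows.

{\bf Step 2.} The image of $\Phi^*$ is the annihilator of $\ker\Phi_*$. By \eqref{e:notimage}, there is therefore a class $u\in H_*(T)$ with $\Phi_*u=0$ and $\pi_*u\neq0$. Singular chains are finite, so there are a finite simplicial pair $(Z,Z_0)$, a map $Z_0\to T$, and a class $u_0\in H_*(Z_0)$ such that
\begin{itemize}
\item $u_0$ maps to $u$, and $u_0$ vanishes in $H_*(Z)$;
\item the composite $Z_0\to T\to\mathcal B$ extends to $Z$.
\end{itemize}
Denote the composite $Z_0\to T\to\M$ again by $\pi$. Since $\pi_*u_0\neq0$, it does not extend to $Z$.

{\bf Step 3.} We define the family over $Z_0\times(0,1]$. In the first case of Step 1, let $A_{z,s}=A_{\pi(z)}$. In the second case, choose $\rho>0$ so small that the three balls $B_\rho(x_i(z))$ are disjoint and stay away from $\partial X$ for all $z\in Z_0$. Let $A_{z,s}$ be obtained from $A_{\pi(z)}$ by inserting instantons of scale $s\rho/4$ in these balls, with the frames given by $z$.

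By Lemma \ref{l:insert} and the remark after it, $D(A_{z,s})\to0$ and $H(A_{z,s})\to\pi(z)$ uniformly as $s\to0$. By Step 2, the bundle over $X\times Z_0\times\{1\}$ extends over $X\times Z$, together with its boundary trivialization. Hence the family extends over $Z$. \qed

\section{Existence of solutions on domains with holes}\label{s:holes}

\subsection{Proof of Theorem \ref{t:holes}.}
By duality, $H_3(X;\Z_2)\cong H^1(X,\partial X;\Z_2)$. If $\partial X$ is disconnected, this group is nonzero by the exact sequence of the pair. If $\M=\emptyset$, Theorem \ref{t:main} applies directly, so assume that $\M\neq\emptyset$.

A nonzero class $w\in H^1(X,\partial X;\Z_2)$ assigns a sign $w(\alpha)=\pm1$ to each path between base points. This assignment is multiplicative and homotopy invariant. It is trivial on loops in $\partial X$, and it is not identically $1$. Since $-1$ is central and belongs to every $G_j$, the map $c\mapsto wc$ preserves \eqref{e:cocycle}. It is a continuous map of the finite polyhedron $\M$ to itself without fixed points. By the Lefschetz fixed point theorem, $\M$ does not have the rational homology of a point. Theorem \ref{t:main} now gives the result. \qed

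\subsection{Proof of Theorem \ref{t:zero}.}
(1) Take $A_0$ to be the product connection, and put $\Pi=\pi_1(X/\partial X)$. Then \eqref{e:cocycle} gives $\M=\operatorname{Hom}(\Pi,SU(2))$. In particular, every anti-self-dual extension is flat. Reversing the orientation shows the same for self-dual extensions.

If $\Pi$ maps onto $\Z$, as it does when $\partial X$ is disconnected, then $H^1(X,\partial X;\Z_2)\neq0$ and Theorem \ref{t:holes} applies. Otherwise the trivial homomorphism is isolated in $\M$. Indeed, if nontrivial homomorphisms $c_n$ converged to it, then $(c_n-1)/|c_n-1|$ would subconverge to a nonzero additive homomorphism $\Pi\to\Im\HH$. By hypothesis $\M$ contains another point, so $\M$ is disconnected and Theorem \ref{t:main} applies. In both cases we obtain solutions $A_n$ satisfying \eqref{e:conclusion}.

These solutions are not flat, so they are neither self-dual nor anti-self-dual. Thus $E(A_n)>|\kappa(A_n)|$. On the other hand, inserting small instantons or anti-instantons into the product connection shows that the infimum of $E$ in each topological class is $|\kappa|$. So $A_n$ is not a minimizer.

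It remains to check irreducibility. Suppose that a solution reduces to $U(1)$. After a constant change of $\sigma$ on each boundary component, it is a $U(1)$-connection with zero boundary value. Its curvature then lies in a fixed lattice in the finite-dimensional space of closed and coclosed $2$-forms $F$ with $\iota^*F=0$. The map $F\mapsto F^+$ is injective on this space: an anti-self-dual element vanishes on $\partial X$, and hence everywhere by unique continuation. The nonzero values of $D$ on reducible solutions are therefore bounded away from zero. So $A_n$ is irreducible for large $n$.

(2) By Alexander duality, $H_2(\Omega;\Z)$ and $H_3(\Omega;\Z)$ are torsion free, and $H_3(\Omega;\Z)\neq0$ exactly when $\partial\Omega$ is disconnected. In that case we apply (1). If $H_2(\Omega;\Z)\neq0$, then $H^2(X,\partial X;\Z)$ has an element of infinite order. By relative Hodge theory, each of its nonzero multiples is represented by the curvature of a non-flat $U(1)$ solution with zero boundary value.

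Finally, a simply connected domain with $H_2=H_3=0$ is contractible, by the theorems of Hurewicz and Whitehead. \qed

\section*{Appendix: Curvature computations}

Put $u=y/|y|$. Then $\theta=u\,du^{-1}$, so $d\theta=-\theta\wedge\theta$ and
$$
\omega=d(r^2\theta)=2r\,dr\wedge\theta-r^2\,\theta\wedge\theta.
$$
The Hodge star exchanges the $2$-forms containing $dr$ with those tangent to the spheres. Since $\omega$ is self-dual, it exchanges the two summands above. Each of them therefore has self-dual part $\omega/2$. Formula \eqref{e:radial} now follows from
$$
F_{f\theta}=f'\,dr\wedge\theta-f(1-f)\,\theta\wedge\theta.
$$

{\bf Proof of Lemma \ref{l:insert}.}
Let $f=\zeta(r/\rho)f_\lambda$. For $r<\lambda$ we have $A^\lambda=f\theta$, and the gauge transformation $u$ turns this into
$$
(1-f)\,u^{-1}du=\frac{1+\lambda^2r^2/\rho^4}{\lambda^2+r^2}\,\Im(\bar y\,dy),
$$
which is smooth. Regluing by $u$ changes the relative Chern number by that of the anti-self-dual BPST instanton. Hence $\kappa$ increases by $4\pi^2$.

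With $s=r/\rho$, we have
$$
rf'+2f(1-f)=s\zeta'(s)f_\lambda+2\zeta(1-\zeta)f_\lambda^2.
$$
Note that $r^2f_\lambda=\lambda^2(1-f_\lambda)$. For $s\le1-\delta$, formula \eqref{e:radial} thus gives, in the Euclidean metric,
$$
F^+_{f\theta}=-t\,(1-f_\lambda)\big(1-\tfrac12\zeta f_\lambda\big)\,\omega=-t\omega+O(tf_\lambda).
$$
For $1-\delta\le s\le1$, the same formula gives $|F^+_{f\theta}|\le Cf_\lambda/r^2\le Ct$.

In normal coordinates the metric differs from the Euclidean one by $O(r^2)$, and $|F_{f\theta}|\le Cf_\lambda/r^2$. Using the true metric therefore changes $F^+_{f\theta}$ by $O(f_\lambda)$. Finally,
$$
F_{A^\lambda}=F_{\beta B}+F_{f\theta}+[\beta B\wedge f\theta],
$$
and $|B|\le Cr\sup|F_A|$ in the radial gauge. The commutator is thus bounded by $C_1f_\lambda$. The difference $F_{\beta B}-F_B$ is bounded, and it is supported in $\{r\le2\lambda\}$, where $f_\lambda\ge1/5$. These estimates together give \eqref{e:insert}. \qed

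\end{document}
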